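\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Non-scattering wavenumbers can fill an interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Abstract}
Given a compact interval of positive wavenumbers and a dimension $d\ge2$, we construct a smooth, real, nonzero contrast, supported in the unit ball of $\R^d$, that fails to scatter some incident wave at every wavenumber of the interval. The medium is isotropic and independent of the frequency, and the incident waves solve the Helmholtz equation in all of $\R^d$. Superposing them gives a pulse which crosses the medium and leaves no trace outside it.

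\section{Introduction}

A coated lens reflects nothing at the color for which it was designed, and a little at the neighboring colors. Perfect transparency is an effect of interference, and one expects to lose it as soon as the frequency is changed. We will show that this expectation is wrong for the simplest model of a penetrable scatterer. One fixed smooth medium can be invisible to some incident wave at every frequency of an arbitrarily wide band.

It is hard for a medium not to scatter, even at a single wavenumber. The wavenumber must be an \emph{interior transmission eigenvalue}, and the eigenfunction must extend beyond the scatterer as a free wave. Bl{\aa}sten, P\"aiv\"arinta and Sylvester \cite{BPS} showed that the second requirement is a real one: if the scatterer has a right angle corner, no eigenfunction extends. The same is now known for many other corners and edges \cite{PSV,EH}, and for very general boundary singularities at which the incident wave does not vanish \cite{CV,SS}. For large classes of smooth shapes, plane waves or Herglotz waves with a fixed density are scattered at all but finitely many wavenumbers \cite{VX,Xiao}. In the other direction, spherically symmetric media can have a sequence of non-scattering wavenumbers \cite{CM}, and other media can be built so as not to scatter at one given wavenumber \cite{SS,KLSS}.

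How large can the set of non-scattering wavenumbers be? For anisotropic media it can be everything, because a change of variables produces an invisible medium; further anisotropic examples are in \cite{CHLX}. Isotropic media have no such invariance. Their non-scattering wavenumbers are discrete whenever their transmission eigenvalues are. This was proved under a sign condition on the contrast in \cite{CKP}, and under a sign condition near the boundary in \cite{Sylvester}. The survey \cite{CVsurvey} lists the spectrum without such conditions as a long standing open problem. We know of no earlier isotropic medium whose non-scattering wavenumbers have positive measure.

Our construction has two ingredients. The first is a normal form for the scattering matrix of certain media that oscillate near the boundary of their support. It rests on the observation that a run of about $p$ vanishing moments of a radial contrast gives $p$ zeros, at known positions in the plane of $k^2$, to each of many partial waves at once. This yields far more zeros than there are partial waves. We produce the vanishing moments with a Blaschke product, as in the usual proof of the M\"untz--Sz\'asz theorem \cite[Chapter 15]{Rudin}. The second ingredient uses these zeros as poles for rational approximation. The idea here goes back to Wolff \cite{Wolff}, who found that a nontrivial series of simple fractions can vanish identically in a region when its poles accumulate on the whole boundary (see also \cite{RS}). It is the large number of poles that makes our incident waves extend to all of $\R^d$.

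We now fix the model. Let $B$ be the open unit ball of $\R^d$, and let the \emph{contrast} $m$ be real and supported in $\overline B$; the square of the index of refraction is $1-m$. An \emph{incident wave} is a solution of
\begin{equation}\label{free}
(\Delta+k^2)v=0\quad\text{in }\R^d,
\end{equation}
and for $k>0$ its \emph{scattered wave} is the outgoing solution of
\begin{equation}\label{scat}
(\Delta+k^2)u=k^2m(v+u)\quad\text{in }\R^d.
\end{equation}
By Rellich's lemma, the far field of $u$ vanishes exactly when $u=0$ outside $B$. We say that $v$ is \emph{not scattered} if \eqref{scat} has a solution that vanishes outside $B$, which makes sense for complex $k$ too. If this happens for some $v\not\equiv0$, we call $k$ a \emph{non-scattering wavenumber}. Such a $k$ is a transmission eigenvalue for every bounded domain that contains $\overline B$.

This definition is more demanding than those of \cite{CVsurvey,CHLX}, where $v$ need only be defined near the scatterer. It is less demanding than that of \cite{BPS}, where $v$ must be a Herglotz wave. We do not control the growth of our waves at infinity, so we do not decide whether Herglotz waves can do the same. Nor do we decide whether the band can be the whole half line.

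\section{A Whole Band Need Not Scatter}\label{secMain}

We write $\lambda=k^2$ and $r=|x|$.

\begin{theorem}\label{main}
Let $d\ge2$ and $\Lambda>1$. There is a real $m\in C^\infty(\R^d)$, supported in $\overline B$ and not identically zero, such that every complex $k$ with
\[
\Lambda^{-1}<|k^2|<\Lambda
\]
is a non-scattering wavenumber. The incident waves $v_\lambda\not\equiv0$ and the solutions $u_\lambda$ of \eqref{scat} that vanish outside $B$ can be taken holomorphic in $\lambda$, and real for real $\lambda$. The contrast can be taken in any neighborhood of zero in $C^\infty(\R^d)$.
\end{theorem}

\begin{corollary}
For such a contrast, with $|m|<1$, there are smooth real functions $U$ and $V\not\equiv0$ on $\R\times\R^d$ with
\[
\partial_t^2V=\Delta V,\qquad (1-m)\partial_t^2U=\Delta U,\qquad U=V\ \text{ for }|x|\ge1\text{ and all }t.
\]
Both decay faster than any power of $t$, locally uniformly in $x$.
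\end{corollary}
\begin{proof}
Take a real $\psi\not\equiv 0$ in $C_c^\infty(\Lambda^{-1/2},\Lambda^{1/2})$, and integrate $v_{k^2}$ and $v_{k^2}+u_{k^2}$ against $\psi(k)\cos(kt)\,dk$. Fourier inversion shows that $V\not\equiv0$, and integration by parts in $k$ gives the decay.
\end{proof}

Here is an outline of the proof of Theorem \ref{main}. In a basis of spherical waves, scattering is described by a symmetric matrix $F(\lambda)$, and we need a null vector whose entries decay faster than exponentially. For a radial contrast $F$ is diagonal. We add small nonradial terms which link a sequence of degrees $h_0<h_1<\cdots$ into a chain. Up to very small errors, the condition for a null vector becomes
\[
\mu_{h_0}-\cfrac{1}{\mu_{h_1}-R_1-\cfrac{\theta_1^2}{\mu_{h_2}-R_2-\cdots}}=0 .
\]
Each $R_j(\lambda)$ is a rational function whose poles lie just outside an annulus $A_j$, and whose residues are small but otherwise free. We choose $R_j$ to remove the middle Laurent coefficients of the error left by the earlier stages. What remains is so small on the narrower annulus $A_{j+1}$ that $R_{j+1}$ can deal with it, in spite of the tiny factor $\theta_j^2$. The incident wave is entire because $\log(1/\theta_j)/(h_{j+1}-h_j)\to\infty$. We can afford this, with annuli that do not collapse, because $R_j$ has many more than $h_j$ poles.

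We begin with the matrix. Let $Y_\ell$ be the spherical harmonic of degree $\ell$ and mean square one which is a real polynomial in $x_1/r$ with positive leading coefficient. \emph{The letters $\ell,\ell',\nu$ will always denote even nonnegative integers.} Let $\HH\subset L^2(B)$ be the closed span of the functions $f(r)Y_\ell$. It consists of the even functions of $x_1$ and $r$. We use the bilinear pairing $\langle f,g\rangle=|S^{d-1}|^{-1}\int_Bfg$. The functions
\begin{equation}\label{el}
e_\ell=r^\ell Y_\ell\sum_{i\ge0}\frac{(-\lambda r^2/4)^i}{i!\,(\ell+d/2)_i},\qquad (a)_i=a(a+1)\cdots(a+i-1),
\end{equation}
solve \eqref{free}, and $|e_\ell|\le C(1+\ell)^dr^\ell e^{|\lambda|r^2}$.

The operator $\Delta+\lambda$ has a radial fundamental solution which is entire in $\lambda$ and real for real $\lambda$.\footnote{With $a=d/2-1$, it is a constant times $(k/r)^aJ_{-a}(kr)$ for odd $d$, and a constant times $(k/r)^a(N_a(kr)-\frac2\pi J_a(kr)\log k)$ for even $d$, where $N_a$ is the Neumann function.} Let $G$ denote convolution with it. For a smooth $q\in\HH$ supported in $\overline B$, and $\eta>0$ so small that $\norm{\eta\lambda Gq}<1$ on $\HH$, put
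\[
F_{\ell\ell'}=\big\langle e_\ell,\;q(1-\eta\lambda Gq)^{-1}e_{\ell'}\big\rangle .
\]
The Neumann series shows that $F$ is symmetric.

\begin{lemma}\label{criterion}
Suppose that $|a_\ell|^{1/\ell}\to0$ and $\sum_{\ell'}F_{\ell\ell'}a_{\ell'}=0$ for every $\ell$. Then $v=\sum a_\ell e_\ell$ solves \eqref{free} and is not scattered by $m=\eta q$.
\end{lemma}
\begin{proof}
The series converges locally uniformly in $\R^d$. Put $f=q(1-\eta\lambda Gq)^{-1}v$ and $u=\eta\lambda Gf$. Then $f=q(v+u)$, so $u$ solves \eqref{scat}. By hypothesis $\langle e_\ell,f\rangle=0$ for all $\ell$. Since $f\in\HH$, separation of variables shows that $f$ annihilates every solution of the Helmholtz equation near $\overline B$. The fundamental solution centered at a point outside $\over{}\overline B$ is one of these, so $u$ vanishes there.
\end{proof}

Next we fix the scales. Let $\eps=10^{-6}$, let $h_0$ be a large even integer, and for $j\ge0$ put $h_{j+1}=h_j+g_j$, where
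\begin{gather*}
g_j=2\lceil h_j^{0.8+\eps}\rceil,\quad P_j=2\lceil h_j^{0.8}\rceil,\quad S_j=2\lceil h_j^{0.75}\rceil,\quad p_j=2\lceil h_j^{0.7}\rceil,\quad s_j=\lceil h_j^{0.35}\rceil,\\
\delta_j=e^{-S_j},\qquad \Lambda_j=\Lambda\exp(h_j^{-0.02}),\qquad A_j=\{\Lambda_j^{-1}\le|\lambda|\le\Lambda_j\}.
\end{gather*}
We often drop the subscript $j$. All statements are for $h_0$ sufficiently large. Unless we say otherwise, the positive constants $c$, $C$ and those in $O(\cdot)$ depend only on $d$ and $\Lambda$, and $o(1)$ tends to zero as $h_0\to\infty$, uniformly in everything else. Note that $h^{O(p)}=\delta^{o(1)}$.

Let $I_j$ be the set of integers in $[h_j,h_j+P_j/2]$. Its first $S_j$ elements form $I_j^0$, the next $p_j+2s_j$ form $I_j^+$, and the next $p_j+2s_j$ form $I_j^-$. Let $W_j^\pm$ consist of the first $s_j$ even elements of $I_j^\pm$, and put
\[
n_j^\pm=\max W_j^\pm,\qquad W_j=W_j^+\cup W_j^- .
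\]
The last even element of $I_j^\pm$ is then $n_j^\pm+p_j$. The decay of the null vector will be measured by
\[
L(t)=h_0^{-\eps}+\log\log\max(t,h_0)-\log\log h_0,\qquad \tau(t)=\int_0^tL .
\]
Put $\tau_\ell=\tau(h_j)$ if $\ell\in I_j$ with $j\ge1$, put $\tau_\ell=\tau(h_1)$ if $\ell\in I_0$, and put $\tau_\ell=\tau(\ell)$ otherwise. Let $\theta_j=\exp(\tau_{h_j}-\tau_{h_{j+1}})$. Then $\tau_\ell/\ell\to\infty$ and
\begin{gather}
\theta_0=1,\qquad \exp(-g_j\log\log h_j)\le\theta_j\le\exp(-h_j^{0.8})\quad(j\ge1),\label{theta}\\
|\tau_\ell-\tau(\ell)|\le C\ell^{0.8}\log\log(16+\ell).\label{taudiff}
\end{gather}
On $I_0$, the last bound holds because $L(h_1)\le2h_0^{-\eps}$.

Finally, an \emph{admissible family} $b$ consists, for each $j\ge1$ and each $\ell\in W_j\cup\{h_j\}$, of a real polynomial $b_\ell(\lambda)$ of degree less than $p_j$ whose coefficients are at most $\delta_j^{0.99}$ in modulus. These families form a compact set in the product topology. We can now state the normal form.

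\begin{theorem}\label{normal}
There are numbers $w_\ell>0$ with $w_\ell^{1/\ell}\to1$, functions $\mu_\ell(\lambda)$, a number $\eta_0>0$, and a continuous map $b\mapsto q\in C^\infty(\R^d)$ on the admissible families, with $q\in\HH$ real and supported in $\overline B$, such that for $0<\eta\le\eta_0$ and $|\lambda|\le2\Lambda$
\[
\widetilde F:=\Big(\frac{F_{\ell\ell'}}{w_\ell w_{\ell'}}\Big)=\operatorname{diag}(\mu_\ell)-\Theta+\sum_{j\ge1}\Gamma_j+K .
\]
All these matrices are symmetric. Their entries are continuous in $(\lambda,b)$, holomorphic in $\lambda$, and real for real $\lambda$. Moreover:
\begin{enumerate}[i)]
\item\label{iTheta} $\Theta$ has the entry $\theta_j$ at $(h_j,h_{j+1})$ and $(h_{j+1},h_j)$, for $j\ge0$, and no other nonzero entries.
\item\label{iMu} If $\ell$ lies in no $I_j^\pm$, then $\frac12\le|\mu_\ell|\le\frac32$. Also $|\mu_{h_j}-e^{\kappa_j\lambda}|\le\delta_j^4$, where $\kappa_j=1/h_j$ for $j\ge1$ and $\kappa_0=-\kappa_1$.
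\item\label{iWall} If $\ell\in I_j^\pm$, then $\mu_\ell=\lambda^{n^\pm-\ell}(\lambda^p+\rho_\ell)$. The constant $\rho_\ell$ is positive on $W_j^\pm$ and zero on the rest of $I_j^\pm$. For consecutive elements of $W_j^\pm$ we have $2\le\rho_\ell/\rho_{\ell+2}\le4p^2$, and
\[
\min_{W_j^+}\rho_\ell=2\Lambda_j^{p},\qquad\max_{W_j^-}\rho_\ell=\tfrac12\Lambda_j^{-p}.
\]
\item\label{iGamma} $\Gamma_j$ is supported in $I_j\times I_j$, and the moduli of its entries have sum at most $\delta_j^{0.98}$. Its row $h_j$ has the entry $b_{h_j}$ on the diagonal, $\lambda^{(n^\pm-\ell)/2}b_\ell$ at $\ell\in W_j^\pm$, and zero elsewhere.
\item\label{iK} $|K_{\ell\ell'}|\le\exp\big(-|\tau_\ell-\tau_{\ell'}|-(h_0+\ell+\ell')^{0.8}\big)$.
\end{enumerate}
\end{theorem}

Let $\PP_j$ be the set of zeros of the polynomials $\lambda^p+\rho_\ell$, $\ell\in W_j$. By item \ref{iWall}), these $2sp$ zeros are distinct, lie outside $A_j$, and have moduli between $1/(3\Lambda)$ and $3\Lambda$. Since $p$ is even, none is real. For $f$ continuous on $A_j$ and holomorphic inside, let $\Pi_jf$ be the part of its Laurent series with exponents $-sp\le i<sp$. The second ingredient is an interpolation estimate.

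\begin{proposition}\label{rational}
For each such $f$ there are unique numbers $a_\zeta$, $\zeta\in\PP_j$, with
\[
\Pi_j\sum_{\zeta\in\PP_j}\frac{a_\zeta}{\lambda-\zeta}=\Pi_jf .
\]
They satisfy $|a_\zeta|\le h_j^{Cp_j}\sup_{A_j}|f|$.
\end{proposition}

We will switch the poles on one stage at a time. Fix an admissible $b$, an integer $J\ge0$ and $\lambda\in A_J$, and put $F^J=\widetilde F-\sum_{j>J}\Gamma_j$. We look for a vector $c_\ell=e^{\tau_{h_0}-\tau_\ell}X_\ell$, with $X$ bounded, such that
\begin{equation}\label{trunc}
X_{h_0}=1,\qquad X_\ell=0\ \text{ on }\bigcup_{j>J}W_j,\qquad (F^Jc)_\ell=0\ \text{ for every other }\ell .
\end{equation}

\begin{lemma}\label{solve}
Problem \eqref{trunc} has a unique solution, which we denote by $c^J$, $X^J$. It is continuous in $(\lambda,b)$, holomorphic in $\lambda$ inside $A_J$, and real for real $\lambda$. It satisfies $|X_\ell|\le2$ and $|X_{h_j}-1|\le\frac12$. For $\ell\in I_j\setminus\{h_j\}$ we have $|X_\ell|\le\delta_j^{0.9}$, and $|X_\ell|\le\delta_j^3$ if $j>J$.
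\end{lemma}
\begin{proof}
Multiply the $\ell$-th equation by $e^{\tau_\ell-\tau_{h_0}}$. Since $\tau_\ell$ is constant on each $I_j$, the equations become
\begin{equation}\label{fixed}
\mu_{h_j}X_{h_j}=X_{h_{j-1}}-(NX)_{h_j}\quad(j\ge1),\qquad \mu_\ell X_\ell=-(NX)_\ell\quad\text{otherwise}.
\end{equation}
Here $N$ is the sum of the $\Gamma_j$ with $j\le J$, of the entries $-\theta_j^2$ at $(h_j,h_{j+1})$ for $j\ge1$, and of $K'_{\ell\ell'}=e^{\tau_\ell-\tau_{\ell'}}K_{\ell\ell'}$. By \eqref{theta} and item \ref{iK}), the last two parts have absolute row sums $o(1)$, and at most $\delta_j^4$ in the rows $\ell\in I_j$. For the rows $\ell\in I_j^\pm$ that occur in \eqref{fixed}, item \ref{iWall}) gives
\[
|\mu_\ell|\ge\tfrac12|\lambda|^{n^\pm+p-\ell}\ge\delta_j^{0.01},
\]
because either $\rho_\ell=0$ or $\lambda\in A_J\subset A_j$. We also have $\sum_j|\mu_{h_j}-1|=o(1)$ and $\sum_j\delta_j^{0.9}=o(1)$.

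Now regard $NX$ as given and solve \eqref{fixed}, recursively along the $h_j$ and by division elsewhere. This defines an affine map of the bounded sequences whose linear part has norm $o(1)$. Its constant term is $1+o(1)$ at the $h_j$ and zero elsewhere. The Neumann series gives the solution, its dependence on the parameters, and the first two bounds. The other two bounds are read off from \eqref{fixed}.
\end{proof}

The equation in row $h_0$ was left out of \eqref{trunc}. Its defect is $\Phi_J=(F^Jc^J)_{h_0}$. The next lemma says that stage $j$ changes the defect by a multiple of
\[
R_j=\sum_{\ell\in W_j}\frac{b_\ell^2}{\lambda^p+\rho_\ell}-b_{h_j}.
\]

\begin{lemma}\label{step}
We have $|\Phi_0|\le\delta_1^3$ on $A_0$. For $j\ge1$ put
\[
t_j=\theta_0\cdots\theta_{j-1},\qquad U_j=t_j^2X^{j-1}_{h_j}X^j_{h_j}.
\]
Then on $A_j$
\[
\Phi_j=\Phi_{j-1}+U_j(E_j-R_j),\qquad |E_j|\le\delta_j^{2.5}.
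\]
\end{lemma}
\begin{proof}
For $J=0$, equation \eqref{fixed} gives $X_{h_1}=e^{-\kappa_1\lambda}+O(\delta_1^4)$. Since $\theta_0=1$, we have $\Phi_0=\mu_{h_0}-X_{h_1}+O(\delta_0^4)$. The exponentials cancel because $\kappa_0=-\kappa_1$, and this proves the first claim.

Write $c,X$ for the solution with $J=j-1$, and $c',X'$ for the one with $J=j$. By \eqref{trunc} and symmetry,
\[
\Phi_j=c\cdot F^jc'=c'\cdot F^{j-1}c+c\cdot\Gamma_jc'
=\Phi_{j-1}+\sum_{\ell\in W_j}c'_\ell(Kc)_\ell+c\cdot\Gamma_jc' ,
\]
where all sums converge absolutely. On $I_j$ we have $c=t_jX$ and $c'=t_jX'$. Lemma \ref{solve} and the bound on the row sums of $K'$ therefore give
\[
t_j^{-2}(\Phi_j-\Phi_{j-1})=X_h(\Gamma_jX')_h+O(\delta^3).
\]
For $\ell\in W_j$, equation \eqref{fixed} reads $\mu_\ell X'_\ell=-(\Gamma_j)_{\ell h}X'_h+O(\delta^{1.88})$. Using items \ref{iWall}) and \ref{iGamma}), we conclude that
\[
(\Gamma_jX')_h=X'_h\Big(b_h-\sum_{\ell\in W_j}\frac{(\Gamma_j)_{h\ell}^2}{\mu_\ell}\Big)+O(\delta^{2.85})=-X'_hR_j+O(\delta^{2.85}).\qedhere
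\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\eta\le\eta_0$. We parametrize $R_j$ by the square roots of its residues. For $j\ge1$ and each $\zeta\in\PP_j$ with $\Im\zeta>0$, take a complex parameter $\xi_\zeta$ with $|\xi_\zeta|\le\delta_j$, and fix a square root of $p\zeta^{p-1}$. For $\ell\in W_j$, let $b_\ell$ be the real polynomial of degree less than $p$ with
\[
b_\ell(\zeta)=\xi_\zeta\,(p\zeta^{p-1})^{1/2}\qquad\text{whenever }\zeta^p=-\rho_\ell,\ \Im\zeta>0 .
\]
The nodes are equally spaced on a circle, so its coefficients are at most $C^p\delta$. Let $b_{h_j}$ be the polynomial part of $\sum b_\ell^2/(\lambda^p+\rho_\ell)$; its coefficients are sums of coefficients of the $b_\ell^2$. This family is admissible, $|R_j|\le\frac12$ on $A_j$, and
\begin{equation}\label{Rj}
R_j=\sum_{\zeta\in\PP_j,\ \Im\zeta>0}\bigg(\frac{\xi_\zeta^2}{\lambda-\zeta}+\frac{\overline{\xi_\zeta}^{\,2}}{\lambda-\overline\zeta}\bigg).
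\end{equation}

Every $\Phi_j$ depends on all the parameters, so we have to treat the stages simultaneously. Define functions on $A_j$ by $\Xi_0=\Phi_0$ and
\[
f_j=\Xi_{j-1}/U_j+E_j,\qquad \Xi_j=U_j\,(1-\Pi_j)(f_j-R_j)\qquad(j\ge1).
\]
We claim that, for all values of the parameters,
\begin{equation}\label{fj}
|f_j|\le2\delta_j^{2.5}\quad\text{on }A_j .
\end{equation}
For $j=1$ this follows from Lemma \ref{step}. If it holds for $j$, then $|f_j-R_j|\le1$ on $A_j$. Since $sp\ge2h^{1.05}$ and $\log(\Lambda_j/\Lambda_{j+1})\ge0.01\,gh^{-1.02}$, Cauchy's estimates show that on $A_{j+1}$
\[
|\Xi_j/U_j|\le2\sum_{i\ge sp}(\Lambda_{j+1}/\Lambda_j)^i\le h\exp(-0.02\,gh^{0.03}).
\]
By \eqref{theta}, $|U_j/U_{j+1}|\le9\exp(2g\log\log h)$. Hence $|\Xi_j/U_{j+1}|\le e^{-g}\le\delta_{j+1}^3$, which gives \eqref{fj} for $j+1$.

Now fix $J$, and set the parameters of the stages $j>J$ to zero. We solve the equations
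\begin{equation}\label{eqs}
\Pi_jR_j=\Pi_jf_j,\qquad 1\le j\le J .
\end{equation}
Let $a_\zeta(\xi)$ be the numbers that Proposition \ref{rational} assigns to $f_j$. They are continuous in $\xi$, and $|a_\zeta|<\delta_j^2$ by \eqref{fj}. Since $f_j$ is real for real $\lambda$, uniqueness gives $a_{\overline\zeta}=\overline{a_\zeta}$. By \eqref{Rj}, the system \eqref{eqs} is therefore
\[
\xi_\zeta^2=a_\zeta(\xi)\qquad\text{for all }\zeta\in\PP_1\cup\dots\cup\PP_J\text{ with }\Im\zeta>0 .
\]
For $0\le t\le1$, the map $\xi\mapsto(\xi_\zeta^2-ta_\zeta(\xi))_\zeta$ has no zero on the boundary of the polydisc of parameters, where some $|\xi_\zeta|$ equals $\delta_j$. For $t=0$ its Brouwer degree is a power of two. So it has a zero for $t=1$.

At this zero $\Xi_j=U_j(f_j-R_j)=\Xi_{j-1}+U_j(E_j-R_j)$ for $j\le J$. Lemma \ref{step} then shows that $\Xi_j=\Phi_j$, and in particular
\[
|\Phi_J|\le|U_J|\le4t_J^2\quad\text{on }A_J .
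\]

Let $J\to\infty$. Along a subsequence every parameter converges, so that $q$ converges in $C^\infty$. By Montel's theorem we may also assume that every $X_\ell^J$ converges locally uniformly on $\Lambda^{-1}<|\lambda|<\Lambda$. For fixed $\ell$ and large $J$, the sum $(\widetilde Fc^J)_\ell$ equals $0$ or $\Phi_J$. Item \ref{iK}) lets us pass to the limit in this sum, and $t_J\to0$. We obtain one $q$, and a holomorphic vector $c(\lambda)$, with
\[
\widetilde Fc=0,\qquad c_{h_0}=1,\qquad |c_\ell|\le2e^{\tau_{h_0}-\tau_\ell}.
\]
Because $\tau_\ell/\ell\to\infty$ and $w_\ell^{1/\ell}\to1$, Lemma \ref{criterion} applies to $v_\lambda=\sum c_\ell e_\ell/w_\ell\not\equiv0$. The contrast $m=\eta q$ is not zero, since $F_{00}\ne0$. It is as small as we like, since $q$ lies in a compact subset of $C^\infty$ which does not depend on $\eta$.
\end{proof}

Theorem \ref{normal} is proved in Section \ref{secNormal}, using the estimates of Section \ref{secProfiles}. Proposition \ref{rational} is proved in Section \ref{secRational}.

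\section{Estimates for Radial Profiles}\label{secProfiles}

The part of $F$ that is linear in $q$ depends only on moments. If $r^{d-1}f(r)$ is bounded, put $\widehat f(n)=\int_0^1f(r)r^{2n+d-1}dr$. Multiplying the series \eqref{el} gives
\begin{equation}\label{born}
\langle e_\ell,fY_\nu e_{\ell'}\rangle=\Upsilon_{\nu\ell\ell'}\sum_{i\ge0}(-\lambda)^i\gamma_i^{\ell\ell'}\widehat f(n+i),\qquad n=\frac{\ell+\ell'}2,
\end{equation}
where $\Upsilon_{\nu\ell\ell'}$ is the mean of $Y_\nu Y_\ell Y_{\ell'}$ over the sphere. We have
\begin{equation}\label{gaunt}
\begin{gathered}
|\Upsilon_{\nu\ell\ell'}|\le\norm{Y_\nu}_\infty\le C(1+\nu)^d,\\
\Upsilon_{\nu\ell\ell'}=0\ \text{ if }|\ell-\ell'|>\nu,\qquad\Upsilon_{\nu\ell\ell'}\ge c\ \text{ if }|\ell-\ell'|=\nu .
\end{gathered}
\end{equation}
For the last bound, note that $\Upsilon_{\nu,\ell,\ell+\nu}=k_\nu k_\ell/k_{\ell+\nu}$, where $k_\ell$ is the leading coefficient of the normalized Gegenbauer polynomial $Y_\ell$, and that $2^{-\ell}k_\ell$ has a positive limit \cite[\S4.7]{Szego}. It is immediate from \eqref{el} that
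\begin{equation}\label{gammabd}
\frac1{i!\,(4\ell+2d+4i)^i}\le\gamma_i^{\ell\ell'}\le\frac1{i!\,(2\ell+d)^i}\qquad(\ell\le\ell').
\end{equation}
On the diagonal, the series for the square of a Bessel function \cite[\S5.4]{Watson} gives
\begin{equation}\label{gammaex}
\gamma_i^{nn}=\frac{(a-\frac12)_i}{i!\,(a)_i\,(2a-1)_i},\qquad
\frac{\gamma_{i-1}^{n+1,n+1}}{\gamma_i^{nn}}=\frac{4a^2\,i}{2a+i-1},\qquad a=n+\frac d2 .
\end{equation}
We use this formula for odd $n$ as well.

We will prescribe moments on a sparse set. Put $\bar h_j=(h_j+h_{j+1})/2$. The integers within distance $P_j$ of $h_j$, and those within distance $P_j$ of $\bar h_j$, form the two \emph{blocks} of stage $j$. Let $Z$ be the union of all the blocks. It has at most $Ct^{1-\eps}$ elements below $t$, so $\sum_{a\in Z}1/a=o(1)$, and
\[
\BB(z)=\prod_{a\in Z}\frac{a-z}{a+z}
\]
is holomorphic and bounded by $2$ for $\Re z\ge-\frac12$. The same holds for $\BB(z)/(z-y)$ when $y\in Z$. Put
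\[
\alpha=1-\eps/2,\qquad\phi(z)=A(1+z)^\alpha ,
\]
where the constant $A\ge1$ will be chosen in Section \ref{secNormal}, depending only on $d$ and $\Lambda$. The natural size of the $n$-th moment will be
\[
\omega(n)=e^{-\phi(n)}\prod_{a\in Z}\frac{\max(1,|a-n|)}{a+n},
\]
and we will measure deviations from it in powers of
\[
\sigma_j=h_j^{-P_j/1000}.
\]
Note that $h^{O(S)}$ and $e^{O(P\log\log h)}$ are both $\sigma^{o(1)}$.

\begin{lemma}\label{omega}
The following hold for nonnegative integers $n$ and $u$.
\begin{enumerate}[a)]
\item\label{oa} $\exp(-Cn^{1-\eps}\log(2+n))\le e^{\phi(n)}\omega(n)\le1$. For fixed $n$, the middle term tends to $1$ as $h_0\to\infty$.
\item\label{ob} $\omega(n+1)\le Cn^{0.8}\omega(n)$ for $n\ge1$, and $\omega(n)\le Cn^{0.8}\omega(n+1)$ for $n\ge h_0/2$. Here $C$ does not depend on $A$.
\item\label{oc} If $|n-h_j|\le h_j/50$ and $2u\le g_j$, then
\[
\sigma_j^{0.1}\le\frac{\omega(n)}{\sqrt{\omega(n-u)\omega(n+u)}}\le\sigma_j^{-0.1}.
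\]
\end{enumerate}
\end{lemma}
\begin{proof}
For \ref{oa}), each factor with $a\le2n$ is at least $1/(3n)$, and each of the others is at least $e^{-4n/a}$.

For \ref{ob}), note that $\omega$ decreases for $n<h_0/2$. For larger $n$, replace $n$ by $n+1$. The numerators that belong to the nearest block telescope, so their product changes by a factor of at most $Cn^{0.8}$ in either direction. Between $n/2$ and $2n$ the blocks have length $O(n^{0.8})$ and are at least $cn^{0.8+\eps}$ apart. Thus the sum of $1/|a-n|$ over all the other blocks is $O(n^{-\eps}\log n)=o(1)$. These numerators, the denominators and $e^{-\phi}$ together change by a factor $1+o(1)$.

For \ref{oc}), at most six blocks meet $[n-g,n+g]$. If one of them has $2P'+1$ elements, then $P'\le1.03P$, and at each of the points $n$, $n\pm u$ the product of its numerators lies between $(P'!)^2$ and $(2g)^{2P'+1}$. The logarithms of these two bounds differ by at most $3\eps P\log h$. Every other numerator contributes at most $g^2/(a-n)^2$ to the second difference of $\log\omega$, and these terms have sum $O(P)$. The denominators and $\phi$ contribute $O(g^2/h)$. So the logarithm of the quotient has modulus at most $18\eps P\log h+O(P)\le10^{-4}P\log h$.
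\end{proof}

For $y\in Z$, let
\[
D_y(z)=\tfrac12\big(\phi(y)+\phi'(y)(z-y)-\phi(z)\big).
\]
Taylor's formula gives
\begin{equation}\label{D}
D_y(t)\ge c\,(t-y)^2(t+y)^{\alpha-2}\qquad(t\ge0).
\end{equation}
To treat one more profile at the same time, we allow the symbol $y=*$, with $D_*=0$.

\begin{lemma}\label{profiles}
There are real $f_y\in C^\infty(0,\infty)$, for $y\in Z\cup\{*\}$, which vanish for $r\ge1$ and satisfy
\begin{equation}\label{env}
|f_y(r)|\,r^{2t+d-1}\le C(1+t)e^{-\phi(t)-D_y(t)}\qquad(t\ge0).
\end{equation}
The moments $\widehat f_*(n)$ vanish on $Z$ and have modulus $\omega(n)$ off $Z$. For $y\in Z$,
\[
\widehat f_y(y)=\omega(y),\qquad \widehat f_y=0\ \text{ on }Z\setminus\{y\},\qquad|\widehat f_y(n)|=\frac{\omega(n)e^{-D_y(n)}}{|n-y|}\ \text{ off }Z .
\]
On $r\ge r_0>0$, each derivative of $f_y$ is bounded by $e^{-cy^\alpha}$ times a constant that depends on $r_0$ and on the order.
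\end{lemma}
\begin{proof}
Let $H_*=e^{-\phi}\BB$ and $H_y=\pm e^{-\phi-D_y}\BB/(z-y)$, with the sign that makes $H_y(y)$ positive. These functions take the stated values at the integers. Each is the product of $e^{-\phi/2}$ with a function that is at most $2e^{-\phi(t)/2-D_y(t)}$ on the line $\Re z=t\ge-\frac12$. Here we use the first of the two inequalities
\[
\Re\phi(z)\ge\phi(\Re z),\qquad \Re\phi(z)\ge A\cos(\alpha\pi/2)|1+z|^\alpha,
\]
which follows from the concavity of $\log\cos$. Together they show that the integral of $|e^{-\phi/2}|$ over that line is at most $C(2+t)e^{-\phi(t)/2}$. Define
\[
f_y(r)=\frac1{\pi i}\int_{\Re z=t}H_y(z)\,r^{-2z-d}\,dz .
\]
This is real and independent of $t$, and the line $\Re z=t-\frac12$ gives \eqref{env}. Letting $t\to\infty$ shows that $f_y=0$ for $r>1$. Mellin inversion gives $\widehat f_y=H_y$. For the derivatives, differentiate under the integral on $\Re z=0$ and use $D_y(0)\ge cy^\alpha$.
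\end{proof}

An \emph{atom} is a function $af_y(r)Y_\nu$ with $y\in Z$, $\nu\le y^{0.81}$ and $a\in[-1,1]$. Our contrasts will be built from
\begin{equation}\label{q}
q^0=f_*+\sum_{y,\nu}a_{y\nu}f_yY_\nu,\qquad q=\chi(r/r_0)\,q^0,
\end{equation}
where the terms of the sum are atoms, $r_0\le\frac14$, and $\chi$ is a fixed smooth function with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Each derivative of $Y_\nu$ grows only polynomially in $\nu$. So by Lemma \ref{profiles} the series for $q$ converges in $C^\infty(\R^d)$, uniformly in the coefficients.

The last estimate of this section shows that we may ignore both the cutoff and multiple scattering. The reason is that $\phi$ is concave: two interactions cost $e^{-2\phi(\ell/2)}$, which is much less than $e^{-\phi(\ell)}$. This is also where we need $L$ to grow slowly.

\begin{proposition}\label{multiple}
Let $F^{\mathrm{lin}}_{\ell\ell'}=\langle e_\ell,q^0e_{\ell'}\rangle$. Given $\beta>0$, we can choose $r_0$ and then $\eta_0$, independently of the coefficients in \eqref{q}, so that for $\eta\le\eta_0$ and $|\lambda|\le2\Lambda$
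\[
|F_{\ell\ell'}-F^{\mathrm{lin}}_{\ell\ell'}|\le\beta\exp\Big(-\frac{\phi(\ell)+\phi(\ell')}2-|\tau(\ell)-\tau(\ell')|-c(\ell+\ell')^\alpha\Big).
\]
\end{proposition}
\begin{proof}
We first note that, for every $c>0$,
\begin{equation}\label{sum}
\sum_{y\in Z}\ \sum_{\nu\le y^{0.81}}e^{-cy^\alpha+\nu L(\ell+\nu)}\le C_c(1+\ell).
\end{equation}
Indeed $L(t)\le\log\log(16+t)$. So $\nu L(\ell+\nu)-cy^\alpha/2$ is bounded above by a constant if $y\ge\ell$, and by $C_c(\log\log(16+2\ell))^6\le C_c'+\log(1+\ell)$ if $y<\ell$.

By \eqref{env} with $t=0$, the cutoff changes the contribution of an atom to $F^{\mathrm{lin}}_{\ell\ell'}$ by at most $Ce^{-cy^\alpha}(2r_0)^{\ell+\ell'+1}$. This contribution vanishes unless $|\ell-\ell'|\le\nu$, and in that case $|\tau(\ell)-\tau(\ell')|\le\nu L(\ell+\nu)$. Here and below, $f_*$ is treated like a single atom with $\nu=0$. By \eqref{sum},
\[
|\langle e_\ell,qe_{\ell'}\rangle-F^{\mathrm{lin}}_{\ell\ell'}|\le Cr_0(1+\ell)2^{-\ell-\ell'}e^{-|\tau(\ell)-\tau(\ell')|}.
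\]
As $\alpha<1$, this is at most half of the stated bound when $r_0$ is small. Fix such an $r_0$; the remaining constants may depend on it.

Let $\pi_\ell$ be the projection of $\HH$ onto the functions $f(r)Y_\ell$, and put
\[
\norm f_\tau=\sum_\ell e^{\tau(\ell)}\norm{\pi_\ell f}_2 .
\]
The operator $G$ commutes with $\pi_\ell$ and is bounded from $L^2(B)$ to $H^1(B)$, so $\norm{G\pi_\ell}\le C/(1+\ell)$. An atom, once cut off, is bounded by $Ce^{-cy^\alpha}$ and changes the degree by at most $\nu$. Thus \eqref{sum} gives $\norm{q\pi_\ell f}_\tau\le C(1+\ell)\norm{\pi_\ell f}_\tau$, and $qG$ is bounded in the norm $\norm\cdot_\tau$.

Fix $\vartheta$ with $2^{\alpha-1}<\vartheta<1$. Taking a weighted geometric mean of \eqref{env} at $t=\ell/2$ and at $t=0$, we see that the product of $e_\ell$ with a cut off atom has $L^2$ norm at most $C(1+\ell)e^{-\vartheta\phi(\ell/2)-cy^\alpha}$. Using \eqref{sum} again,
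\begin{align*}
\norm{qe_{\ell'}}_\tau&\le C(1+\ell')^2e^{\tau(\ell')-\vartheta\phi(\ell'/2)},\\
|\langle qe_\ell,Gf\rangle|&\le C(1+\ell)^2e^{-\tau(\ell)-\vartheta\phi(\ell/2)}\norm f_\tau .
\end{align*}
By symmetry we may assume $\ell\ge\ell'$. We insert these two bounds into
\[
F_{\ell\ell'}-\langle e_\ell,qe_{\ell'}\rangle=\eta\lambda\big\langle qe_\ell,\;G(1-\eta\lambda qG)^{-1}qe_{\ell'}\big\rangle .
\]
Since $\vartheta\phi(\ell/2)\ge\vartheta2^{-\alpha}\phi(\ell)$ and $\vartheta2^{-\alpha}>\frac12$, the claim follows for small $\eta$.
\end{proof}

\section{Proof of Theorem \ref{normal}}\label{secNormal}

We first choose a radial function, which gives the $w_\ell$ and the $\mu_\ell$. We then add atoms which give $\Theta$ and the $\Gamma_j$, and finally check that everything else satisfies item \ref{iK}).

\medskip\noindent\emph{The radial part.}
Define $M(n)$ on the two blocks of stage $j$ as follows.
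\begin{itemize}
\item Outside $I_j$, put $M(n)=h^{-0.1}\omega(n)$.
\item On $I_j^0$, put $M(h+i)=\sigma^{10}\omega(h)(-\kappa_j)^i/(i!\,\gamma_i^{hh})$.
\item On $I_j^\pm$, let $M$ vanish except at $n^\pm$ and $n^\pm+p$. Put $M(n^++p)=\sigma^{11}\omega(h)$ and $M(n^-+p)=\sigma^{12}\omega(h)$. The values $M(n^\pm)>0$ are fixed below.
\item On the rest of $I_j$, put $M(n)=\omega(n)\max\big(\sigma^{13},h^{-0.1(1+h+P/2-n)}\big)$. At the first point $n_*$ of this range the maximum is $\sigma^{13}$.
\end{itemize}
Our radial function is $f_*+\sum_{y\in Z}M(y)f_y/\omega(y)$. Its moments on $Z$ are the $M(n)$, and we use the same notation for its other moments. By \eqref{born}, its matrix is diagonal, with entries
\begin{equation}\label{diag}
\sum_{i\ge0}(-\lambda)^i\gamma_i^{\ell\ell}M(\ell+i).
\end{equation}
If $\ell$ lies in no $I_j^\pm$, put $w_\ell^2=|M(\ell)|$ and define $w_\ell^2\mu_\ell$ to be the sum \eqref{diag}. If $\ell\in I_j^\pm$, put
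\[
w_\ell^2=\gamma^{\ell\ell}_{n^\pm+p-\ell}\,M(n^\pm+p),
\]
and let $w_\ell^2\mu_\ell$ consist of the terms of \eqref{diag} with $\ell+i\in I_j^\pm$. Then $\mu_\ell$ has the form stated in item \ref{iWall}), with
\[
\rho_n=\frac{\gamma^{nn}_{i}\,M(n^\pm)}{\gamma^{nn}_{i+p}\,M(n^\pm+p)},\qquad i=n^\pm-n\ge0 .
\]
For $1\le i\le2s$, formula \eqref{gammaex} gives
\[
\frac{\rho_n}{\rho_{n+1}}=\frac{i+p}{i}\cdot\frac{2n+d+i-1}{2n+d+i+p-1}\in[2,2p].
\]
We choose $M(n^\pm)$ so that the extreme values of $\rho_\ell$ are as stated. This proves item \ref{iWall}). By \eqref{gammabd}, the quotient $M(n^\pm)/M(n^\pm+p)$ and the quotients $w_\ell/w_{n^\pm}$, $\ell\in I_j^\pm$, are $h^{O(p)}$.

By \eqref{gammaex}, $|M|$ grows by a factor $2+o(1)$ at each step within $I_j^0$. In particular $w_\ell\ge w_h$ there. By Lemma \ref{omega} \ref{ob}), $\omega(n)=\sigma^{o(1)}\omega(h)$ for $h\le n\le n_*$. Hence
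\begin{equation}\label{levels}
\frac{w_\ell^2}{\omega(\ell)}=\sigma^{10+o(1)},\ \ \sigma^{11+o(1)},\ \ \sigma^{12+o(1)}\qquad\text{on }I_j^0,\ I_j^+,\ I_j^-\text{ respectively},
\end{equation}
and the same holds for the nonzero values of $|M|/\omega$. It follows that $|M(y)|/\omega(y)\le2y^{-0.1}$ throughout $Z$. For $n\notin Z$ we have $\sum_{y\in Z}y^{-0.1}/|n-y|=o(1)$, so Lemma \ref{profiles} gives
\[
\tfrac12\omega(n)\le|M(n)|\le\tfrac32\omega(n)\qquad(n\notin Z).
\]
We record the resulting lower bounds:
\begin{equation}\label{wlow}
w_\ell^2\ge\sigma_j^{13}\omega(\ell)\ \text{ on }I_j,\qquad w_\ell^2\ge c(1+\ell)^{-0.1}\omega(\ell)\ \text{ outside }\textstyle\bigcup_jI_j .
\end{equation}
With Lemma \ref{omega} \ref{oa}) they imply
\begin{equation}\label{wcrude}
\tfrac32\ge w_\ell^2\ge c\exp\big(-\phi(\ell)-C\ell^{1-\eps}\log(2+\ell)\big),
\end{equation}
so $w_\ell^{1/\ell}\to1$.

We turn to item \ref{iMu}). If $n\ge1$ lies in no $I_j^\pm$, then
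\begin{equation}\label{growth}
|M(n+i)|\le|M(n)|\prod_{i'=1}^iC(n+i')^{0.9}\le|M(n)|\,(2Cn^{0.9})^i\,i!\,,
\end{equation}
with $C$ independent of $A$. For $n$ outside the $I_j$, this follows from Lemma \ref{omega} \ref{ob}), because $|M|/\omega$ is at least $cn^{-0.1}$ at $n$ and at most $\frac32$ everywhere. For $n\ge n_*$ in $I_j$ the same argument works, because $M/\omega$ grows by at most $h^{0.1}$ at each step until it reaches $h^{-0.1}$. For $n\in I_j^0$, recall that $|M|$ at most triples at each step within $I_j^0$, and that its later values, up to and including $M(n_*)$, are smaller than $|M(n)|$.

By \eqref{gammabd} and \eqref{growth}, the $i$-th term of \eqref{diag} is at most $(C\Lambda\ell^{-0.1})^i|M(\ell)|$. So there is an $\ell_*$, independent of $A$, such that for $\ell>\ell_*$ the terms with $i\ge1$ add up to at most $|M(\ell)|/2$. For $\ell\le\ell_*$, Lemma \ref{omega} \ref{oa}) and \eqref{gammabd} bound their sum by
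\[
6e^\Lambda e^{\phi(\ell)-\phi(\ell+1)}|M(\ell)| .
\]
We choose $A$ so large that this too is at most $|M(\ell)|/2$. Thus $\frac12\le|\mu_\ell|\le\frac32$.

Suppose that $\ell$ lies in one of $I_j^0$, $I_j^+$, $I_j^-$, and consider the terms of \eqref{diag} with $\ell+i$ beyond that interval. Those with $\ell+i\ge n_*$ add up to at most $2M(n_*)$, by \eqref{gammabd} and by \eqref{growth} at $n_*$. Together with \eqref{levels}, this shows that
\begin{equation}\label{tail}
\text{these terms have sum at most }\sigma^{1-o(1)}w_\ell^2 .
\end{equation}
For $\ell=h$, the other terms add up to $w_h^2\sum_{i<S}(\kappa_j\lambda)^i/i!$. This completes the proof of item \ref{iMu}).

\medskip\noindent\emph{The couplings.}
In the expansion \eqref{born} for an atom $af_yY_\nu$, we call the term with $n+i=y$ the \emph{principal term}. It is present when $n\le y$, and equals
\begin{equation}\label{principal}
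a\,\omega(y)\,\Upsilon_{\nu\ell\ell'}\,\gamma^{\ell\ell'}_{y-n}\,(-\lambda)^{y-n}.
\end{equation}
Write $b_{\ell,i}$ for the coefficient of $\lambda^i$ in $b_\ell$. At stage $j$ we add three kinds of atoms to the radial function, the last two only for $j\ge1$.
\begin{enumerate}[A)]
\item\label{aA} One atom with $y=\bar h_j$ and $\nu=g_j$, whose coefficient is given by
\[
a\,\omega(y)\,\Upsilon_{\nu h_jh_{j+1}}=-\theta_jw_{h_j}w_{h_{j+1}}.
\]
\item\label{aB} For $0\le i<p$, one atom with $y=h+i$ and $\nu=0$, whose coefficient is given by
\[
(-1)^ia\,\omega(y)\,\gamma_i^{hh}=w_h^2\,b_{h,i}.
\]
\item\label{aC} For each sign and $0\le i<p$, atoms with $y=(h+n^\pm)/2+i$ and $\nu=\ell-h$, one for each $\ell\in W_j^\pm$. Their coefficients $a_\ell$ solve
\[
(-1)^{i'}\omega(y)\,\gamma_{i'}^{h\ell'}\sum_{\ell\in W_j^\pm}\Upsilon_{\ell-h,h,\ell'}\,a_\ell=w_hw_{\ell'}\,b_{\ell',i}\qquad(\ell'\in W_j^\pm),
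\]
where $i'=i+(n^\pm-\ell')/2$.
\end{enumerate}
By \eqref{gaunt}, the $s\times s$ matrix $(\Upsilon_{\ell-h,h,\ell'})$ is triangular, and its inverse is bounded by $h^{O(s)}$. Hence
\begin{equation}\label{amp}
|a|\,\omega(y)\le h^{O(p)}\delta^{0.99}\times\begin{cases}w_h^2&\text{for \ref{aB})},\\ w_hw_{n^\pm}&\text{for \ref{aC})}.\end{cases}
\end{equation}
For all three kinds we have
\begin{equation}\label{amp2}
|a|\,e^{\nu L(y)}\le\sigma^{9.9-o(1)}.
\end{equation}
For \ref{aB}) and \ref{aC}) this follows from \eqref{amp}, \eqref{levels} and $\nu\le2S$. For \ref{aA}) it follows from Lemma \ref{omega} \ref{oc}) and $\theta_je^{gL(y)}\le e^{CP}$. The latter holds for $j\ge1$ because $L'(t)\le1/t$, and for $j=0$ because $L(h_1)\le2h_0^{-\eps}$.

We have now defined a function $q^0$ of the form \eqref{q}, and $q$ depends continuously on $b$. We single out the following principal terms, together with their transposes, and divide them by $w_\ell w_{\ell'}$:
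\begin{itemize}
\item for \ref{aA}), the one at $(h_j,h_{j+1})$;
\item for \ref{aB}), those in $I_j^0\times I_j^0$;
\item for \ref{aC}), those in $I_j^0\times I_j^\pm$, with the sign of the atom.
\end{itemize}
The first group makes up $-\Theta$, and we define $\Gamma_j$ to be the sum of the other two. Row $h_j$ of $\Gamma_j$ is as in item \ref{iGamma}), by the choice of the coefficients; it vanishes at $\ell'\in I_j^\pm\setminus W_j^\pm$ because $\ell'-h>\nu$ there. By \eqref{principal}, \eqref{amp} and $w_\ell\ge w_h$ on $I_j^0$, the moduli of the entries of $\Gamma_j$ add up to at most $h^{O(p)}\delta^{0.99}\le\delta^{0.98}$. This proves items \ref{iTheta}) and \ref{iGamma}).

\medskip\noindent\emph{The remainder.}
Let $K$ be what is left of $\widetilde F$. Fix $\ell\le\ell'$ and put $n=(\ell+\ell')/2$. By the \emph{size} of a contribution to $F_{\ell\ell'}$ we mean its modulus times $e^{|\tau_\ell-\tau_{\ell'}|}/(w_\ell w_{\ell'})$. We split the contributions to $K$ into four groups, and show that each has total size at most
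\begin{equation}\label{goal}
\tfrac14\exp\big(-(h_0+2n)^{0.8}\big).
\end{equation}

The first group consists of the terms \eqref{tail} for $\ell=\ell'\in I_j^\pm$. Their size $\sigma^{1-o(1)}$ is less than \eqref{goal}.

The second group consists of the coupling atoms with $|n-y|>y/100$. For these, \eqref{D} gives $D_y(n)\ge c(n+y)^\alpha$. By \eqref{env} with $t=n$, such an atom contributes at most $Cy^d(1+n)e^{-\phi(n)-D_y(n)}$. It contributes only if $\ell'-\ell\le y^{0.81}$, and then $|\tau_\ell-\tau_{\ell'}|\le C(n+y)^{0.82}$. We use \eqref{wcrude}, the concavity of $\phi$, and the facts that $\alpha>1-\eps$ and $y\ge h_0/2$. They show that its size is at most $\exp(-c(n+y)^\alpha)$. The sum over $y$ and $\nu$ is less than \eqref{goal}.

The third group consists of the coupling atoms with $|n-y|\le y/100$, apart from the terms singled out above. It is empty unless $n\ge h_0/2$, and it has $O(n^2)$ members. So it is enough to show that an atom of stage $j$ contributes a size of at most $\sigma_j^{1/3}$. We may assume $\ell'-\ell\le\nu$. Since $|D_y'|\le1$ on $[y/2,\infty)$, Lemma \ref{profiles}, Lemma \ref{omega} \ref{ob}) and \eqref{gammabd} bound the $i$-th term of \eqref{born} by
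\[
Ch^d\,|a|\,\omega(n)\,e^{-D_y(n)}\,(Ch^{-0.2})^i .
\]
By \eqref{taudiff} and $L'(t)\le1/t$,
\[
|\tau_\ell-\tau_{\ell'}|\le\nu L(y)+\nu|n-y|/y+O(P\log\log h),
\]
and \eqref{D} gives $\nu|n-y|/y-D_y(n)\le C\nu^2y^{-\alpha}\le P$. With \eqref{amp2} and Lemma \ref{omega} \ref{oc}), we find that the $i$-th term has size at most
\begin{equation}\label{size}
\sigma^{9.7}\,(Ch^{-0.2})^i\,\frac{\sqrt{\omega(\ell)\omega(\ell')}}{w_\ell w_{\ell'}} .
\end{equation}
Any $I_{j'}$ that contains $\ell$ or $\ell'$ has $\sigma_{j'}\ge\sigma^{1.03}$. So if at most one of $\ell,\ell'$ lies in $\bigcup I_{j'}$, then by \eqref{wlow} the fraction in \eqref{size} is at most $\sigma^{-7}$, and we are done.

Suppose that both lie in $\bigcup I_{j'}$. Then the fraction is at most $\sigma^{-14}$. Since $(Ch^{-0.2})^{P/3}\le\sigma^{60}$, the terms with $i\ge P/3$ are small enough. As $\ell'-\ell\le g$, the two indices lie in the same interval $I_{j'}$ or in consecutive ones. So $n$ lies at most $0.6P$ above the center of a block, and not below it. Thus $n+i\in Z$ for all $i<P/3$, and by Lemma \ref{profiles} all these terms vanish except possibly the principal one. That term occurs only if $n\le y<n+P/3$, and we examine it for each kind of atom.
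\begin{itemize}
\item For \ref{aA}) we must have $\ell\in I_j$, $\ell'\in I_{j+1}$ and $n\le\bar h_j$. This forces $(\ell,\ell')=(h_j,h_{j+1})$, and the term belongs to $\Theta$.
\item For \ref{aB}) we must have $\ell=\ell'\in I_j^0$, and the term belongs to $\Gamma_j$.
\item For \ref{aC}) we must have $\ell,\ell'\in I_j$. Since $\ell\le y<h+S$, we get $\ell\in I_j^0$. Also $\ell'\le y+\nu/2<n^\pm+p$. If $\ell'\in I_j^\pm$, the term belongs to $\Gamma_j$. Otherwise $\ell'$ lies in an earlier one of the three intervals, so $w_{\ell'}\ge\sigma^{-1/2+o(1)}w_{n^\pm}$ by \eqref{levels}. As $\tau_\ell=\tau_{\ell'}$, \eqref{principal} and \eqref{amp} show that the size is at most $\sigma^{1/2-o(1)}$.
\end{itemize}
This disposes of the third group. We now fix $h_0$, large enough for all the estimates so far and for those of Sections \ref{secMain} and \ref{secRational}.

The fourth group is $F_{\ell\ell'}-F^{\mathrm{lin}}_{\ell\ell'}$. By Proposition \ref{multiple}, \eqref{taudiff} and \eqref{wcrude}, its size is at most
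\[
C\beta\exp\big(-cn^\alpha+Cn^{1-\eps}\log(2+n)\big).
\]
This is less than \eqref{goal} for every $n$ if $\beta$ is small enough. That choice determines $r_0$ and $\eta_0$, and finishes the proof of Theorem \ref{normal}.\qed

\section{Proof of Proposition \ref{rational}}\label{secRational}

Assume that $\sup_{A_j}|f|=1$, so that the Laurent coefficients of $f$ satisfy $|f_i|\le\Lambda_j^{-|i|}$. On $A_j$, the poles that come from $W_j^+$ contribute only nonnegative powers of $\lambda$, and those from $W_j^-$ only negative powers. We may therefore treat the two sets separately.

A sum of simple fractions with poles from $W_j^+$ is the same thing as a quotient $T/\Omega$, where
\[
\Omega(\lambda)=\prod_{\ell\in W_j^+}\Big(1+\frac{\lambda^p}{\rho_\ell}\Big)
\]
and $T$ is a polynomial of degree less than $sp$. The quotient has the required Taylor coefficients if and only if
\[
T\equiv\Omega\sum_{0\le i<sp}f_i\lambda^i\pmod{\lambda^{sp}}.
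\]
This proves existence and uniqueness. The norm $\norm{\sum t_i\lambda^i}=\sum|t_i|\Lambda_j^i$ is submultiplicative, and $\rho_\ell\ge2\Lambda_j^p$, so $\norm T\le2^ssp$. If $\zeta^p=-\rho_\ell$, then item \ref{iWall}) of Theorem \ref{normal} gives
\begin{gather*}
|T(\zeta)|\le\norm T\Big(\frac{\rho_\ell}{\Lambda_j^p}\Big)^s\le4^ssp\,(4p^2)^{s^2},\\
|\Omega'(\zeta)|=\frac p{|\zeta|}\prod_{\ell'\ne\ell}\Big|1-\frac{\rho_\ell}{\rho_{\ell'}}\Big|\ge\frac{2^{-s}}{3\Lambda}.
\end{gather*}
Since $s^2\le p$, the residue $a_\zeta=T(\zeta)/\Omega'(\zeta)$ is at most $h^{Cp}$ in modulus.

For the poles from $W_j^-$, put $\lambda'=1/\lambda$. Then
\[
\lambda\sum_\zeta\frac{a_\zeta}{\lambda-\zeta}=\sum_\zeta\frac{-a_\zeta/\zeta}{\lambda'-1/\zeta},
\]
and the first $sp$ Taylor coefficients of this function of $\lambda'$ are required to be $f_{-1},\dots,f_{-sp}$. Its poles are the zeros of $(\lambda')^p+1/\rho_\ell$, and the numbers $1/\rho_\ell$, $\ell\in W_j^-$, have the same minimum and obey the same bounds on consecutive ratios as the numbers $\rho_\ell$, $\ell\in W_j^+$. So the first case applies, and the proof is complete.\qed

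\end{document}
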